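\documentclass[11pt,reqno]{amsart}
\usepackage{fullpage}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[colorlinks]{hyperref}

\newcommand\C{\mathbb C}
\newcommand\R{\mathbb R}
\newcommand\Z{\mathbb Z}
\newcommand\T{\mathbb T}
\renewcommand\P{\mathbb P}
\newcommand\eps{\varepsilon}
\newcommand\muhat{\hat{\mu}}
\DeclareMathOperator\mult{mult}
\DeclareMathOperator\ord{ord}
\DeclareMathOperator\conv{conv}
\DeclareMathOperator\NS{NS}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{question}{Question}
\numberwithin{equation}{section}

\begin{document}

\title{Nagata's problem on abelian surfaces via theta functions and discriminants}
\author{Claude}
\date{Autonomous unpublished manuscript}

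\begin{abstract}
By a recent theorem of OpenAI, the Seshadri constant of a polarized surface at $r$ very general points attains its volume bound when $r$ is large. For an abelian surface of type $(1,d)$, the thresholds in the literature grow with $d$, and at one point the bound is attained only if $2d$ is a square.

In this paper, we prove that two points are enough: on a very general $(1,d)$-polarized abelian surface, the Seshadri constant at $r$ very general points is $\sqrt{2d/r}$ for all $d\geq 1$ and all $r\geq 2$. This settles the Nagata--Biran--Szemberg conjecture for these surfaces with the best threshold that is valid in every degree. More generally, we show that a very general quasimonomial valuation with weights $(1,t)$ is minimal for every real $t\geq 1+1/\sqrt d$. We deduce that there are nef classes of square zero in which a single point carries almost all of the volume, and that very general cyclic covers of abelian surfaces have maximal one-point Seshadri constants.
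\end{abstract}

\maketitle

The local positivity of line bundles at very general points has lately become much better understood. If $L$ is an ample line bundle on a smooth complex projective surface, its Seshadri constant at $r$ very general points satisfies $\eps(L;r)\leq\sqrt{L^2/r}$, and is called \emph{maximal} when equality holds. The Nagata--Biran--Szemberg conjecture predicts maximality for $r\geq k^2L^2$ whenever $|kL|$ contains a smooth connected curve of positive genus \cite{SS}. OpenAI proved Nagata's conjecture for the plane \cite{OAI1} and maximality for large $r$ on every surface \cite{OAI2}. Bruce \cite[Theorem~A]{Bruce} and Ito \cite[Theorem~7.2]{Ito} obtain the threshold $k^2L^2$ when $|kL|$ contains an integral nodal curve. Results for few points are available on certain rational surfaces \cite{LU}, on K3 surfaces of degree two, and on surfaces in $\P^3$ \cite{Rollenske,Cao}.

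Abelian surfaces behave differently from these last examples. Suppose that $A$ has Picard rank~$1$ and that $L$ has type $(1,d)$, so $L^2=2d$. Then $\eps(L;1)$ is maximal if $2d$ is a square \cite{Steffens}. In all other cases, counting sections that are even under inversion produces a curve that is too singular for maximality to hold \cite{Bauer98,Bauer99}. Seshadri constants along finite subgroups are also known \cite{Fuentes}. At several very general points there are lower bounds \cite{Bauer99,Szemberg,Hanumanthu}, but the thresholds above are at least $2d$, and they leave open how many points are needed before the obstruction disappears. Symplectic ball packings of tori, by comparison, are constrained only by volume \cite{LMS,EV}.

In this paper, we show that on a very general abelian surface the obstruction is confined to the case of one point. Since a polarization of type $(d_1,d_2)$ is a multiple of one of type $(1,d_2/d_1)$, we consider only primitive polarizations.

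\begin{thm}\label{points}
Let $(A,L)$ be a very general $(1,d)$-polarized complex abelian surface, where $d\geq1$.
\begin{enumerate}[(a)]
\item For every $r\geq 2$, we have $\eps(L;r)=\sqrt{2d/r}$.
\item Let $j$ be an integer with $1\leq j\leq\sqrt d$. On the blow-up of $A$ at $j+1$ very general points, with exceptional curves $E_0,\ldots,E_j$, the following class of square zero is nef:
\[
L-\sqrt{\tfrac{2d}{j(j+1)}}\,\bigl(jE_0+E_1+\cdots+E_j\bigr).
\]
\end{enumerate}
\end{thm}

Together with \cite{Steffens,Bauer99}, part (a) determines $\eps(L;r)$ for all $d$ and $r$. For $r\geq 2$ it is irrational unless $2dr$ is a square. In part (b), the first point accounts for the fraction $j/(j+1)$ of the volume.

We derive Theorem~\ref{points} from a statement in which the number of points is replaced by a real parameter. Given local coordinates $(\xi,\eta)$ and $t\geq1$, let $v_t$ be the monomial valuation with $v_t(\xi)=1$ and $v_t(\eta)=t$, and let $\muhat(L;v_t)$ be the supremum of $v_t(s)/k$ over all $k\geq1$ and all nonzero $s\in H^0(A,L^k)$. A dimension count gives $\muhat(L;v_t)\geq\sqrt{2dt}$. Following Dumnicki, Harbourne, K\"uronya, Ro\'e and Szemberg \cite{DHKRS}, we call $v_t$ \emph{minimal} when equality holds. Their valuative form of Nagata's conjecture asks for minimality in very general coordinates; see \cite{Tevelev,Rollenske} for results on rational and ruled surfaces.

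\begin{thm}\label{valuations}
Let $(A,L)$ be a very general $(1,d)$-polarized complex abelian surface. In very general local coordinates, $v_t$ is minimal in each of the following cases:
\begin{enumerate}[(a)]
\item $t\geq 1+1/\sqrt d$;
\item $d\geq 2$ and $t\geq 4/3$;
\item $2d$ is a square and $t\geq 1$.
\end{enumerate}
\end{thm}

When $2d$ is not a square, minimality fails for $t$ close to $1$ (Proposition~\ref{pell}), so some lower bound on $t$ is necessary.

The first steps of the proof use known techniques: we degenerate theta functions to monomials, and then compress the polygon of exponents as in \cite{OAI2,Ito}. The outcome is a trapezoid of area $d$ whose height is a free real parameter. The main step, Proposition~\ref{disc}, gives a sharp bound for $v_t$ on polynomials supported in this trapezoid by counting the zeros of a discriminant. It is this step that reaches weights close to $1$.

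Combining Theorem~\ref{valuations} with a theorem of Rollenske, we obtain the following.

\begin{cor}\label{covers}
Let $(A,L)$ be as above and let $q,e\geq2$. Let $\pi:X\to A$ be the cyclic cover of degree $q$ defined by $L^e$ and a very general member of $|qeL|$. Then $\eps(K_X;x)=\sqrt{K_X^2}$ at a very general point $x\in X$.
\end{cor}

In Section~\ref{sec.background}, we recall what we need about theta functions, valuations and symmetric curves. In Section~\ref{sec.polygons}, we pass from abelian surfaces to polygons. In Section~\ref{sec.trapezoid}, we prove the discriminant inequality and Theorem~\ref{valuations}. Section~\ref{sec.apps} contains the proofs of Theorem~\ref{points} and Corollary~\ref{covers}, followed by some questions.

\section{Background on abelian surfaces and valuations}\label{sec.background}

We work over $\C$. A property holds for a \emph{very general} object if it holds outside a countable union of proper Zariski closed subsets of the parameter space.

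\subsection{Theta functions and Seshadri constants}\label{sec.theta}
Fix $d\geq1$, and put $\Gamma=\Z\oplus d\Z\subseteq\Z^2$ and $\T=(\C^*)^2$. We write $(z,w)$ for the coordinates on $\T$, and $\chi^m=z^aw^b$ for $m=(a,b)\in\Z^2$. For a symmetric $2\times2$ matrix $\tau$ with positive definite imaginary part, the surface $A_\tau=\C^2/(\Z^2+\tau\Gamma)$ is a quotient of $\T=\C^2/\Z^2$. It carries a line bundle $L_\tau$ of type $(1,d)$ such that the pullback of $H^0(A_\tau,L_\tau^k)$ to $\T$ has the basis
\begin{equation}\label{theta}
\theta_\gamma=\sum_{m\in \gamma}\exp\bigl(\pi i\,m^{T}\tau m/k\bigr)\,\chi^m,\qquad \gamma\in\Z^2/k\Gamma .
\end{equation}
Every $(1,d)$-polarized abelian surface arises in this way, and numerically equivalent ample line bundles are translates of one another. The moduli space is irreducible, and its very general member has $\NS(A)=\Z L$. We refer to \cite{BL} for these facts.

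The Seshadri constant of $L$ at distinct points $p_1,\ldots,p_r$ is the infimum of $L\cdot C/\sum_i\mult_{p_i}C$ over the curves $C$ through at least one of them. Equivalently, it is the largest $\eps$ for which $L-\eps\sum E_i$ is nef on the blow-up. Its value at very general points is $\eps(L;r)$.

\begin{rmk}\label{numerical}
Let $C$ be an effective divisor numerically equivalent to $kL$. For every $N\geq 1$, the line bundle $L^{Nk+1}(-NC)$ is ample, hence effective, so $NC$ is contained in a member of $|(Nk+1)L|$. Consider an upper bound for a valuation, or for a positively weighted sum of multiplicities, that is proportional to $k$ and holds on every $|kL|$. Letting $N\to\infty$, we see that it also holds for $C$.
\end{rmk}

\subsection{Charts and quasimonomial valuations}
For $t\geq1$ and a nonzero power series, set
\[
v_t\Bigl(\sum c_{ij}\xi^i\eta^j\Bigr)=\min\{i+tj\mid c_{ij}\neq0\}.
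\]
A \emph{chart} on a complex surface $U$ is a germ of a local biholomorphism $\phi:(\C^2,0)\to U$. It defines the valuation $f\mapsto v_t(f\circ\phi)$. On an algebraic surface, a chart is very general if its finite jets avoid countably many proper closed subsets of the jet spaces.

\begin{defn}
A \emph{series} is a finite-dimensional space $V$ of holomorphic functions on a connected complex surface $U$. We define
\[
\mu_t(V)=\min_{\phi}\ \max_{0\neq f\in V}v_t(f\circ\phi),
\]
where $\phi$ runs over the charts on $U$, and we put $\mu_t(0)=0$.
\end{defn}

The maximum exists because $V$ is finite-dimensional, and the minimum exists because the numbers $i+tj$ form a well-ordered set. For $c\geq0$, we have $\mu_t(V)\leq c$ if and only if, for some chart $\phi$, the following map is injective:
\begin{equation}\label{taylor}
V\longrightarrow\bigoplus_{i+tj\leq c}\C\,\xi^i\eta^j,\qquad f\longmapsto\text{the truncated Taylor series of }f\circ\phi .
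\end{equation}
The number $\mu_t(V)$ is unchanged by isomorphisms of surfaces and by multiplying $V$ by a function without zeros. It can only increase if we enlarge $V$ or restrict to a connected open subset of $U$. Using local trivializations, we define $\mu_t(H^0(A,L^k))$ in the same way. It agrees with $\mu_t$ of the span of the functions \eqref{theta}.

The target of \eqref{taylor} has dimension $c^2/2t+O(c)$, while $h^0(A,L^k)=k^2d$. This gives the inequality $\muhat(L;v_t)\geq\sqrt{2dt}$ in every chart.

\subsection{Symmetric curves}
We recall the obstruction at one point, which is due to Bauer and Szemberg.

\begin{prop}[{\cite[Appendix]{Bauer98}}]\label{pell}
Suppose that $2d$ is not a square, and let $p,q$ be positive integers with $q^2-2dp^2=1$. Then $\eps(L;1)<\sqrt{2d}$, and for $1\leq t<1+\frac1{2dp^2}$ there is no chart in which $v_t$ is minimal.
\end{prop}

\begin{proof}
Take $k=2p$ in \eqref{theta}. Inversion exchanges $\theta_\gamma$ and $\theta_{-\gamma}$, and exactly four classes satisfy $\gamma=-\gamma$. The even sections therefore form a space of dimension $2p^2d+2=q^2+1$. An even germ vanishes to order $2q$ at the origin once $1+3+\cdots+(2q-1)=q^2$ of its coefficients vanish. So some member of $|2pL|$ has a point of multiplicity at least $2q$, and we may translate this point anywhere. Hence $\eps(L;1)\leq 2dp/q<\sqrt{2d}$. By Remark~\ref{numerical} we also have $\muhat(L;v_t)\geq q/p$, which exceeds $\sqrt{2dt}$ in the stated range.
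\end{proof}

\section{Degenerations to polygons}\label{sec.polygons}

The use of initial monomials and of compressions in this section follows \cite{OAI2} and its exposition in \cite[\S\S3--4]{Ito}. We include proofs because we need the statements for $\mu_t$.

\subsection{Limits of series}

\begin{lemma}\label{limit}
Let $W$ be a series, let $\phi$ be a chart that computes $\mu_t(W)$, and let $\Omega$ be a connected neighborhood of $\phi(0)$. Suppose that $V_1,V_2,\ldots$ are series on $\Omega$ with bases that converge locally uniformly to linearly independent elements of $W$. Then $\mu_t(V_n)\leq\mu_t(W)$ for large $n$.
\end{lemma}

\begin{proof}
Take $c=\mu_t(W)$. The matrices of the maps \eqref{taylor} for the $V_n$ converge to a matrix with independent columns, so they eventually have independent columns.
\end{proof}

For a bounded set $P\subseteq\R^2$, let $V(P)$ be the series on $\T$ spanned by the $\chi^m$ with $m\in P\cap\Z^2$. We write $\Delta(a,b)=\conv\{(0,0),(a,0),(0,b)\}$.

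\begin{lemma}\label{initial}
Let $V$ be a series on $U$.
\begin{enumerate}[(a)]
\item Suppose that $U$ is an open subset of $B\times\C$ containing $B\times\{0\}$, where $B\subseteq\C$ is open and connected. For nonzero $f\in V$, write $f=y^jf_j(z)+O(y^{j+1})$ with $f_j\neq0$, and call $y^jf_j(z)$ the leading term of $f$. If a series $W$ on $B\times\C$ contains all of these leading terms, then $\mu_t(V)\leq\mu_t(W)$.
\item If $\mu_s(V)\leq c$ for some $s\geq1$, then $\mu_t(V)\leq\mu_t\bigl(V(\Delta(c,c/s))\bigr)$ for every $t\geq 1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) A basis of $V$ adapted to the filtration by order in $y$ has linearly independent leading terms. For a basis element $f$ of order $j$, the function $\lambda^{-j}f(z,\lambda y)$ converges to the leading term as $\lambda\to0$, uniformly on compact subsets of $B\times\C$. Now apply Lemma~\ref{limit}.

(b) Let $\phi$ compute $\mu_s(V)$, and take a basis of $V$ adapted to the filtration by $v_s$. For a basis element $f$, consider
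\begin{equation}\label{rescale}
\lambda^{-v_s(f\circ\phi)}\,(f\circ\phi)(\lambda\xi,\lambda^s\eta),\qquad\lambda>0 .
\end{equation}
As $\lambda\to0$, these functions converge, uniformly on compact subsets of $\C^2$, to linearly independent polynomials whose exponents satisfy $i+sj\leq c$. We conclude by Lemma~\ref{limit} again.
\end{proof}

\subsection{Compression}

\begin{defn}
For a compact convex polygon $P\subseteq\R^2$, whose vertices need not be rational, let
\[
m_t(P)=\sup\bigl\{\tfrac1k\,\mu_t\bigl(V(kP+u)\bigr)\bigm| k\in\Z_{\geq1},\ u\in\R^2\bigr\}.
\]
For $a$ in the projection of $P$ to the first axis, let $\ell(a)$ be the length of the vertical slice of $P$ over $a$. The \emph{compression} of $P$ is the polygon $P^\flat=\{(a,b)\mid 0\leq b\leq\ell(a)\}$.
\end{defn}

The number $m_t(P)$ is invariant under real translations. It is also invariant under $\mathrm{GL}_2(\Z)$, which acts on $\T$ by automorphisms.

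\begin{lemma}\label{compress}
We have $m_t(P)\leq m_t(P^\flat)$.
\end{lemma}

\begin{proof}
The compression of $kP+u$ is a translate of $kP^\flat$, so it suffices to show that $\mu_t(V(P))\leq\mu_t(V(P^\flat))$ for every $P$. Write $f\in V(P)$ as $\sum_az^af_a(w)$. Each nonzero $f_a$ is a power of $w$ times a polynomial of degree at most $\ell(a)$, so it vanishes at $w=1$ to order at most $\ell(a)$. With $y=w-1$, the leading term of $f$ is therefore a combination of monomials $z^ay^j$ with $(a,j)\in P^\flat$. The claim follows from Lemma~\ref{initial}(a).
\end{proof}

\begin{lemma}\label{triangle}
Let $P$ be a triangle of area $S>0$. Suppose that some primitive integral linear form maps $P$ onto an interval of length $\omega$, and that $t=\omega^2/2S$ is at least $1$. Then $m_t(P)\leq\omega$.
\end{lemma}

\begin{proof}
We may take the linear form to be the first coordinate. Then $P^\flat$ is a triangle with a horizontal base of length $\omega$ and height $2S/\omega=\omega/t$. Compressing once more, with the roles of the axes exchanged, gives $\Delta(\omega,\omega/t)$. By Lemma~\ref{compress}, it is enough to treat this triangle.

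After multiplication by a monomial, $V(k\Delta(\omega,\omega/t)+u)$ consists of polynomials whose exponents $(i,j)$ satisfy $i+tj\leq k\omega$. The substitution $(z,w)=(1+\xi,1+\eta)$ preserves this condition. In that chart, every nonzero element has $v_t\leq k\omega$.
\end{proof}

\subsection{From theta functions to parallelograms}

For $\rho\in\R$, define
\[
\Pi_\rho=\bigl\{(a,b)\in\R^2\bigm| |b|\leq \tfrac d2,\ |a-\rho b|\leq\tfrac12\bigr\}.
\]
This parallelogram has side vectors $(1,0)$ and $(\rho d,d)$, and it is a fundamental domain for $\Gamma$ whatever the value of $\rho$. The next lemma is a form of Mumford's degeneration \cite{Mumford}. Real shears also appear in the symplectic packings of \cite{LMS}.

\begin{lemma}\label{parallelogram}
For all $\rho\in\R$, $t\geq1$ and $k\geq1$, there is a $\tau$ with $\mu_t(H^0(A_\tau,L_\tau^k))\leq k\,m_t(\Pi_\rho)$.
\end{lemma}

\begin{proof}
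Choose $u\in\R^2$ so that no point of $\Z^2$ lies on any of the four lines that bound $k\Pi_\rho+u$. Each class $\gamma\in\Z^2/k\Gamma$ then has exactly one element $m_\gamma$ in $k\Pi_\rho+u$.

Let $Q(a,b)=Mb^2+(a-\rho b)^2$. We claim that, for large $M$, the point $m_\gamma$ is the unique minimizer of $Q(m-u)$ on $\gamma$. If $m\in\gamma\setminus\{m_\gamma\}$ has the same second coordinate as $m_\gamma$, then the second summand of $Q$ is strictly larger at $m-u$ than at $m_\gamma-u$. Otherwise, the first summand is larger by at least a fixed positive multiple of $M$, while the second summand at $m_\gamma-u$ is at most $k^2/4$. This proves the claim.

Regard $Q$ as a symmetric matrix, and put $\tau=i\lambda Q$ with $\lambda>0$. After translating on $\T=\C^2/\Z^2$ by $-\tau u/k$, the function $\theta_\gamma$ becomes a constant multiple of
\[
\sum_{m\in\gamma}\exp\Bigl(-\frac{\pi\lambda}{k}\bigl(Q(m-u)-Q(m_\gamma-u)\bigr)\Bigr)\chi^m .
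\]
As $\lambda\to\infty$, this converges to $\chi^{m_\gamma}$ locally uniformly, by dominated convergence. Lemma~\ref{limit} gives $\mu_t(H^0(A_\tau,L_\tau^k))\leq\mu_t(V(k\Pi_\rho+u))$ for suitable large $\lambda$.
\end{proof}

\section{Discriminants and proof of Theorem~\ref{valuations}}\label{sec.trapezoid}

\subsection{An inequality for three valuations}\label{sec.disc}
For a nonzero $g\in\C[z^{\pm1}]$, let $\ord_0g$, $\ord_1g$ and $\ord_\infty g$ be its orders at the corresponding points of $\P^1$. Since $g$ has no other poles than $0$ and $\infty$,
\begin{equation}\label{product}
\ord_0g+\ord_1g+\ord_\infty g\leq0 .
\end{equation}
Fix real numbers $t$ and $\sigma$. Write a nonzero element of the ring $R=\C[z^{\pm1}][w]$ in the two forms
\[
f=\sum_jf_j(z)\,w^j=\sum_jg_j(z)\,(w-z)^j,
\]
and set
\[
\nu_0(f)=\min_j(\ord_0f_j-\sigma j),\qquad
\nu_\infty(f)=\min_j(\ord_\infty f_j-\sigma j),\qquad
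\nu_1(f)=\min_j(\ord_1g_j+tj).
\]
These are monomial valuations, so each is additive on products. The valuation $\nu_1$ is $v_t$ in the chart at $(1,1)\in\T$ given by $\xi=z-1$ and $\eta=w-z$.

\begin{prop}\label{disc}
Suppose that $1\leq t\leq2$ and $1-\frac t2\leq\sigma\leq\frac t2$. Then every nonzero $f\in R$ satisfies
\[
\nu_0(f)+\nu_1(f)+\nu_\infty(f)\leq\Bigl(\frac t2-\sigma\Bigr)\deg_wf .
\]
\end{prop}

\begin{proof}
Denote the left side by $\nu(f)$ and put $\delta=\deg_wf$. The case $\delta=0$ is \eqref{product}. Both sides are additive on products, and $R$ is a unique factorization domain, so we may assume that $f$ is irreducible with $\delta\geq1$.

Suppose first that $\delta\geq2$. By Gauss's lemma, $f$ is irreducible over $\C(z)$, so its discriminant $D\in\C[z^{\pm1}]$ with respect to $w$ is nonzero. The discriminant is an integral combination of products $f_{j_1}\cdots f_{j_{2\delta-2}}$ with $j_1+\cdots+j_{2\delta-2}=\delta(\delta-1)$. It is unchanged by the substitution $w\mapsto w+z$, so it is given by the same expression in the $g_j$. It follows that
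\begin{align*}
\ord_0D&\geq(2\delta-2)\,\nu_0(f)+\sigma\,\delta(\delta-1),\\
\ord_\infty D&\geq(2\delta-2)\,\nu_\infty(f)+\sigma\,\delta(\delta-1),\\
\ord_1D&\geq(2\delta-2)\,\nu_1(f)-t\,\delta(\delta-1).
\end{align*}
Adding these inequalities and applying \eqref{product} to $D$, we find $(2\delta-2)\,\nu(f)\leq(t-2\sigma)\,\delta(\delta-1)$, as required.

Now let $f=f_1w+f_0$. We must show that $\nu(f)\leq \frac t2-\sigma$. Note that $\sigma\geq0$ and $t-1\leq\frac t2$, and that
\[
\nu_0(f)+\nu_\infty(f)\leq\ord_0f_1+\ord_\infty f_1-2\sigma\leq-2\sigma .
\]
If $f_1(1)=0$, then $f_0(1)\neq0$ by irreducibility. Hence $\nu_1(f)=0$ and $\nu(f)\leq-2\sigma$, which suffices. We may therefore assume that $f_1(1)\neq0$, so that $\nu_1(f)\leq t$. If $f_1$ is not a monomial, then $\ord_0f_1+\ord_\infty f_1\leq-1$, and $\nu(f)\leq t-1-2\sigma\leq\frac t2-\sigma$.

Monomials in $z$ have $\nu=0$, so it remains to treat $f=w+f_0$. If $f_0$ is not constant, it has a pole at $0$ or at $\infty$. Then one of $\nu_0(f),\nu_\infty(f)$ is at most $-1$ and the other is at most $-\sigma$, so $\nu(f)\leq t-1-\sigma\leq\frac t2-\sigma$. If $f_0$ is constant, then $g_0=z+f_0$ and $\nu_1(f)\leq1$. Thus $\nu(f)\leq1-2\sigma$, which is at most $\frac t2-\sigma$ by the lower bound on $\sigma$.
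\end{proof}

\begin{rmk}
The three valuations describe a rank two bundle on $\P^1$ with parabolic structure at $0$, $1$ and $\infty$, in the sense of \cite{MS}, and the case $\delta=1$ says that it is semistable. From this point of view, the proposition is a parabolic instance of the classical description of the curves on a semistable ruled surface \cite{Miyaoka}. Three-point parabolic bundles were recently used to produce nef classes of square zero in \cite{H14}. Our proof does not depend on this interpretation.
\end{rmk}

\begin{cor}\label{trapezoid}
Let $x,h,n$ be positive real numbers such that $t=2x/h$ lies in $[1,2]$ and $h-x\leq n\leq x$. Then the trapezoid
\[
T=\conv\{(0,0),\,(x+n,0),\,(x,h),\,(n,h)\}
\]
satisfies $m_t(T)\leq2x$.
\end{cor}

\begin{proof}
The number $\sigma=n/h$ satisfies the hypotheses of Proposition~\ref{disc}. Let $u=(u_1,u_2)$ and multiply $V(kT+u)$ by $w^{-\lceil u_2\rceil}$. Because $T$ narrows as its second coordinate increases, the monomials $z^aw^j$ of the resulting series satisfy
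\[
0\leq j\leq kh,\qquad u_1+\sigma j\leq a\leq u_1+k(x+n)-\sigma j .
\]
A nonzero element $f$ therefore has $\deg_wf\leq kh$, $\nu_0(f)\geq u_1$ and $\nu_\infty(f)\geq-u_1-k(x+n)$. Since $\frac t2-\sigma\geq0$, Proposition~\ref{disc} gives
\[
\nu_1(f)\leq k(x+n)+\Bigl(\frac t2-\sigma\Bigr)kh=k(x+n)+k(x-n)=2kx. \qedhere
\]
\end{proof}

\subsection{Weights between $1$ and $2$}

We say that $t\geq1$ is \emph{admissible} for $d$ if, for every $k\geq1$, there is a $\tau$ such that
\[
\mu_t\bigl(H^0(A_\tau,L_\tau^k)\bigr)\leq k\sqrt{2dt}.
\]
By Lemma~\ref{parallelogram}, it is enough to find one $\rho$ with $m_t(\Pi_\rho)\leq\sqrt{2dt}$.

\begin{prop}\label{small}
Let $1\leq t\leq2$, and put $x=\sqrt{dt/2}$ and $h=\sqrt{2d/t}$. If the interval $[h-x,x]$ contains a positive integer, then $t$ is admissible. In particular, every $t\in[1,2]$ that satisfies one of the conditions of Theorem~\ref{valuations} is admissible.
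\end{prop}

\begin{proof}
We have $hx=d$, $2x/h=t$ and $2x=\sqrt{2dt}$. Let $n$ be the given integer and take $\rho=(x-d)/(nd)$. The transformation $(a,b)\mapsto(na+b,a)$ lies in $\mathrm{GL}_2(\Z)$. It takes $\Pi_\rho$ to a parallelogram of area $d$ whose side vectors have first coordinates $n$ and $x$.

Since $n\leq x$, the length of the vertical slices of this parallelogram grows linearly from $0$ over an interval of length $n$, is constant over an interval of length $x-n$, and falls linearly to $0$ over an interval of length $n$. Comparing areas, the constant value is $d/x=h$. The compression is therefore a translate of the trapezoid $T$. By Lemma~\ref{compress} and Corollary~\ref{trapezoid}, we have $m_t(\Pi_\rho)\leq2x$.

It remains to find $n$ in the three cases of Theorem~\ref{valuations}. We have $h-x\geq0$ because $t\leq2$.

(a) The interval has length $2x-h=(t-1)h\geq(t-1)\sqrt d\geq1$, so $n=\lfloor x\rfloor$ works.

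(b) Here $x\geq1$ and $h-x\leq x/2$. As $\lfloor x\rfloor\geq x/2$, we may again take $n=\lfloor x\rfloor$.

(c) Write $d=2n^2$. Then $x\geq n$ and $h\leq2n$, so $n\in[h-x,x]$.
\end{proof}

\subsection{Larger weights}

\begin{prop}\label{large}
If $s$ is admissible and $p\geq s$ is an integer, then $p^2/s$ is admissible. Consequently, if $d\geq2$, every $t\geq4/3$ is admissible.
\end{prop}

\begin{proof}
Put $t=p^2/s$ and $c=k\sqrt{2ds}$, and choose $\tau$ with $\mu_s(H^0(A_\tau,L_\tau^k))\leq c$. The triangle $\Delta(c,c/s)$ has area $k^2d$. The form $a+pb$ takes the values $0\leq c\leq pc/s$ at its vertices, and $pc/s=k\sqrt{2dt}$. Lemmas~\ref{initial}(b) and~\ref{triangle} now give $\mu_t(H^0(A_\tau,L_\tau^k))\leq k\sqrt{2dt}$.

Let $d\geq2$. The interval $[\frac43,2]$ is admissible by Proposition~\ref{small}, and taking $p=2$ shows that $[2,3]$ is admissible. If $[p-1,p]$ is admissible for some $p\geq3$, then so is $[p,\frac{p^2}{p-1}]$, which contains $[p,p+1]$. We conclude by induction.
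\end{proof}

\begin{example}
Let $d=2$. The weight $t=2$ comes from the trapezoid with $x=h=\sqrt2$ and $n=1$. The weight $t=3$ takes two steps: the trapezoid with $x=2/\sqrt3$, $h=\sqrt3$ and $n=1$ gives $s=4/3$, and then $3=2^2/s$.
\end{example}

For a principal polarization, Proposition~\ref{small} gives only $t=2$. In this case we replace the trapezoid by a triangle whose apex moves continuously, and choose the apex so that the triangle has the required width. This way of using a continuous parameter comes from \cite{OAI2}.

\begin{prop}\label{principal}
If $d=1$, every $t\geq2$ is admissible.
\end{prop}

\begin{proof}
Let $\omega=\sqrt{2t}\geq2$ and $\rho=\omega-\lfloor\omega\rfloor$. The triangle $P=\conv\{(0,0),(2,0),(\rho,1)\}$ has area $1$, and the form $a+\lfloor\omega\rfloor b$ maps it onto $[0,\omega]$. By Lemma~\ref{triangle}, $m_t(P)\leq\omega$. So it suffices to show that $m_t(\Pi_\rho)\leq m_t(P)$.

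Let $V$ be the series $V(k\Pi_\rho+u)$, multiplied by a power of $w$ so that its monomials $z^aw^i$ satisfy $0\leq i\leq k$ and $c\leq a-\rho i\leq c+k$ for some $c\in\R$. For $f=\sum f_i(z)w^i\in R$, define the valuations
\[
\alpha(f)=\min_i(\ord_0f_i-\rho i),\qquad\beta(f)=\min_i(\ord_\infty f_i+\rho i).
\]
Then $\alpha\geq c$ and $\beta\geq-c-k$ on $V$. The irreducible polynomial $F=(1+z)w-1$ has $\alpha(F)=-\rho$ and $\beta(F)=\rho-1$. Write a nonzero $f\in V$ as $F^jg$, with $g\in R$ not divisible by $F$. We have
\[
\deg_wg\leq k-j,\qquad\alpha(g)\geq c+\rho j,\qquad\beta(g)\geq-c-k+(1-\rho)j .
\]
It follows that $G(z)=(1+z)^{k-j}\,g\bigl(z,\frac1{1+z}\bigr)$ is a nonzero Laurent polynomial. The function $\frac1{1+z}$ has order $0\geq-\rho$ at $0$ and order $1\geq\rho$ at $\infty$. Hence $\ord_0G\geq\alpha(g)$ and $\ord_\infty G\geq\beta(g)-(k-j)$. In other words, every exponent $a$ of $G$ satisfies
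\[
c+\rho j\leq a\leq c+\rho j+2(k-j),
\]
which says that $(a,j)\in kP+(c,0)$.

On the open set $z\neq-1$ of $\T$, the functions $z$ and $y=(1+z)F$ are coordinates, and $(1+z)^k$ has no zeros. The leading term in $y$ of $(1+z)^kf=y^j(1+z)^{k-j}g$ is $y^jG(z)$. We apply Lemma~\ref{initial}(a) with $B=\C\setminus\{0,-1\}$ and with $W$ the span of the monomials $z^ay^j$ for $(a,j)\in kP+(c,0)$. This span is preserved by rescaling $z$, so omitting the line $z=-1$ does not change $\mu_t(W)$. We obtain $\mu_t(V)\leq k\,m_t(P)$.
\end{proof}

\subsection{Proof of Theorem~\ref{valuations}}

For fixed $d$, the weights that satisfy one of the conditions of Theorem~\ref{valuations} form a half-line $[t_0,\infty)$ with $t_0\leq2$. All of them are admissible, by Propositions~\ref{small}, \ref{large} and~\ref{principal}. As $\muhat(L;v_t)\geq\sqrt{2dt}$ always holds, it remains to prove the following.

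\begin{thm}[Theorem~\ref{valuations}]\label{valuations.body}
Let $(A,L)$ be a very general $(1,d)$-polarized abelian surface. In a very general chart on $A$, we have $v_t(s)\leq k\sqrt{2dt}$ for all $t\geq t_0$, all $k\geq1$ and all nonzero $s\in H^0(A,L^k)$.
\end{thm}

\begin{proof}
Choose a family $(\mathcal A,\mathcal L)$ over an irreducible variety $S$ in which every polarized abelian surface of type $(1,d)$ occurs. The direct image of $\mathcal L^k$ is locally free and commutes with base change. Fix $k$ and a rational $t\geq t_0$, put $c=k\sqrt{2dt}$, and let $N\geq c$ be an integer. The $N$-jets of charts on the fibers form an irreducible variety $J$ that is smooth over $S$. Injectivity of \eqref{taylor} for $H^0(A,L^k)$ is a Zariski open condition on $J$, and it holds somewhere because $t$ is admissible. Over a nonempty open subset of $S$, it therefore holds for the general $N$-jet.

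There are countably many pairs $(k,t)$ with $t$ rational, so the inequality holds for all of them when the surface and the chart are very general. For real $t\geq t_0$ and rational $t'>t$, we have $v_t(s)\leq v_{t'}(s)\leq k\sqrt{2dt'}$, and we let $t'$ decrease to $t$.
\end{proof}

\section{Seshadri constants}\label{sec.apps}

\subsection{Proof of Theorem~\ref{points}}

We pass from valuations to distinct points by letting the points collide, as is done for the plane in \cite{DHKRS}.

\begin{lemma}\label{collide}
Let $V$ be a series on $U$ with $\mu_t(V)\leq c$.
\begin{enumerate}[(a)]
\item If $t=r$ is an integer, there are distinct points $p_1,\ldots,p_r\in U$ such that $\sum_i\mult_{p_i}f\leq c$ for all nonzero $f\in V$.
\item If $t=1+1/j$ for an integer $j\geq 1$, there are distinct points $p_0,\ldots,p_j\in U$ such that $j\mult_{p_0}f+\sum_{i\geq1}\mult_{p_i}f\leq jc$ for all nonzero $f\in V$.
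\end{enumerate}
The points can be chosen arbitrarily close to the center of a chart that computes $\mu_t(V)$.
\end{lemma}

\begin{proof}
We first treat the space $W$ of polynomials on $\C^2$ with exponents in $\Delta(c,c/t)$. Let $f\in W$ be nonzero.

(a) Take $p_i=(i,0)$. The curves $\eta=\kappa\prod_{i=1}^r(\xi-i)$, for $\kappa\in\C$, pass through these points and cover a dense subset of $\C^2$. For general $\kappa$, the restriction of $f$ is a nonzero polynomial in $\xi$ of degree at most $c$. It has at least $\sum\mult_{p_i}f$ zeros, counted with multiplicity.

(b) Take $p_0=(0,0)$ and $p_i=(1,i)$ for $1\leq i\leq j$. Consider the curves parametrized by
\[
\xi(s)=1+\kappa\prod_{i=1}^j(s-i),\qquad\eta(s)=s\,\xi(s).
\]
They cover a dense subset of $\C^2$, and $\xi^a\eta^b$ restricts to a polynomial of degree at most $j(a+tb)$. For general $\kappa$, the restriction of $f$ is thus nonzero of degree at most $jc$. It is divisible by the pairwise coprime polynomials $\xi(s)^{\mult_{p_0}f}$ and $(s-i)^{\mult_{p_i}f}$, which gives the inequality.

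In both cases, the conclusion amounts to the injectivity of finitely many jet evaluation maps at the chosen points. (When testing the inequality, any multiplicity above its right side may be replaced by the next integer after the right side.) Now rescale $V$ as in \eqref{rescale}, with weight $t$. The rescaled bases converge to linearly independent elements of $W$, so these maps are injective for small $\lambda$. The images of the $p_i$ under $(\xi,\eta)\mapsto\phi(\lambda\xi,\lambda^t\eta)$ are the required points of $U$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{points}]
We may assume that $\NS(A)=\Z L$ and that the conclusion of Theorem~\ref{valuations.body} holds for $A$.

(a) Since $r\geq2\geq t_0$, we have $\mu_r(H^0(A,L^k))\leq k\sqrt{2dr}$ for every $k$. By Lemma~\ref{collide}(a), there are distinct points $p_1,\ldots,p_r$ such that
\begin{equation}\label{nagata}
\sum_{i=1}^r\mult_{p_i}C\leq k\sqrt{2dr}\qquad\text{for all }C\in|kL| .
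\end{equation}
For fixed $k$ this is a Zariski open condition on the points, so very general points satisfy it for all $k$. By Remark~\ref{numerical}, the inequality then holds for every curve $C$ numerically equivalent to $kL$. Every curve on $A$ is of this form, and $L\cdot C=2dk$. Therefore $\eps(L;r)\geq 2d/\sqrt{2dr}=\sqrt{2d/r}$, which is the volume bound.

(b) The weight $t=1+1/j$ is at least $1+1/\sqrt d$. The same argument with Lemma~\ref{collide}(b) shows that, at very general points, every curve $C$ numerically equivalent to $kL$ satisfies
\[
j\mult_{p_0}C+\sum_{i=1}^j\mult_{p_i}C\leq k\sqrt{2dj(j+1)}=\sqrt{\tfrac{j(j+1)}{2d}}\;L\cdot C .
\]
So the given class is nonnegative on all strict transforms. It is positive on the exceptional curves, and hence nef.
\end{proof}

\subsection{Cyclic covers}

We use the following result, stated here for smooth surfaces. For an integer $q$, the valuation $v_q$ depends only on the curvilinear scheme $\xi^q=\eta=0$.

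\begin{thm}[{Rollenske \cite[Theorem~A]{Rollenske}}]\label{rollenske}
Let $(Y,H)$ be a smooth polarized surface and let $q\geq2$. Suppose that the valuation $v_q$ of a very general curvilinear scheme of length $q$ is minimal for $H$. Let $N$ be a divisor such that the general member of $|qN|$ is reduced, and such that a general curvilinear scheme of length $q$ supported at one point lies in the smooth locus of some member of $|qN|$. If $\pi:X\to Y$ is the cyclic cover of degree $q$ branched along a very general member of $|qN|$, then $\eps(\pi^*H;x)=\sqrt{qH^2}$ for very general $x\in X$.
\end{thm}

\begin{proof}[Proof of Corollary~\ref{covers}]
We apply Theorem~\ref{rollenske} to $(A,L)$ with $N=eL$. The valuation $v_q$ is minimal by Theorem~\ref{valuations}. By \cite{BS}, for $m\geq2$ the $m$-th power of an ample line bundle on an abelian variety generates $(m-2)$-jets at every point. Since $qe-2\geq q$, the system $|qeL|$ is base point free, and it has a member with local equation congruent to $\eta$ modulo $(\xi,\eta)^{q+1}$ in any given chart. This verifies the other hypotheses. Finally, $K_X=(q-1)e\,\pi^*L$, so the Seshadri constant of $K_X$ is maximal along with that of $\pi^*L$.
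\end{proof}

\subsection{Questions and remarks}

When $2d$ is not a square, there is a gap between the weights excluded by Proposition~\ref{pell} and those reached by Proposition~\ref{small}. Our method stops there because the number $n$ has to be an integer.

\begin{question}
Let $(p,q)$ be the smallest positive solution of $q^2-2dp^2=1$. On a very general $(1,d)$-polarized abelian surface, is the very general $v_t$ minimal for all $t\geq1+\frac1{2dp^2}$?
\end{question}

The one-point Seshadri constant takes the same value on all $(1,d)$-polarized abelian surfaces of Picard rank $1$ \cite{Steffens,Bauer99}. Our proof uses a separate degeneration for each $k$, and so it applies only to very general surfaces.

\begin{question}
Does Theorem~\ref{points}(a) hold for every abelian surface of Picard rank $1$?
\end{question}

\end{document}
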